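# The exact $n^{-3/2}$ law for the heat current in a disordered harmonic chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ajanki and Huveneers proved that the mean heat current through a harmonic chain with $n$ random masses lies between two multiples of $n^{-3/2}$, provided the masses have a compactly supported $C^1$ density. We find the exact asymptotics, with an explicit constant, for every mass distribution of finite nonzero variance. The result concerns the random current itself, not only its mean. If all moments are finite, it holds almost surely with a power-saving error.

## 1. Results

### The model

Let $m_1,m_2,\dots$ be positive i.i.d. masses with mean $\mu$ and variance $\sigma^2$. The chain has unit springs, fixed ends $u_0=u_{n+1}=0$, and two Langevin baths:
$$m_k\ddot u_k=u_{k+1}-2u_k+u_{k-1}+\delta_{k1}\big(-a\dot u_1+\sqrt{2aT_L}\,\mathsf w_L\big)+\delta_{kn}\big(-b\dot u_n+\sqrt{2bT_R}\,\mathsf w_R\big).$$
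Here $\mathsf w_L,\mathsf w_R$ are independent white noises. We treat both usual conventions for the friction:

- $a=\lambda m_1$ and $b=\lambda m_n$ with $\lambda>0$, the Casher–Lebowitz model of [1, 2];
- $a$ and $b$ positive constants, as in [5].

Put $\Delta T=T_L-T_R$. The stationary current is given by the standard formula [2, 4]
$$J_n=\frac{\Delta T}{2\pi}\int_0^\infty \mathcal T(\omega)\,d\omega,\qquad \mathcal T(\omega)=4ab\,\omega^2|G_{1n}(\omega)|^2. \tag{1}$$
The matrix $G(\omega)^{-1}$ is tridiagonal, with off-diagonal entries $-1$ and diagonal entries $2-\omega^2m_k-i\omega(a\delta_{k1}+b\delta_{kn})$.

### Previous results

The exponent $3/2$ was conjectured by Visscher (see [2]) and supported by Dhar [3]. To my knowledge, the best rigorous result is that of Ajanki and Huveneers [1]. They assume that the masses have a density which is compactly supported in $(0,\infty)$ and is $C^1$, with bounded derivative, inside its support. For $\Delta T>0$ they prove
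$$c\,\Delta T\,n^{-3/2}\le \mathbb EJ_n\le C\,\Delta T\,n^{-3/2}$$
with unspecified positive constants.

For constant friction $a=b$, Roy and Dhar [5] predicted heuristically that
$$\mathbb EJ_n\sim A'\,\frac{a\mu^2\Delta T}{\pi\sigma^3}\,n^{-3/2},$$
and found $A'\approx17.28$ by a numerical fit. For the different baths of Rubin and Greer, Verheggen [6] proved that the mean current has order $n^{-1/2}$.

### New results

Let $K_1$ be the modified Bessel function of the second kind, and define
$$\Phi(a,b)=\int_{\mathbb R}\frac{ab\,|u|K_1(|u|)}{ae^{-u}+be^{u}}\,du,\qquad 
\mathcal J(a,b)=\frac{32\,\mu^2\,\Delta T}{\pi^{3/2}\sigma^3}\,\Phi(a,b). \tag{2}$$

**Theorem 1.** *Assume only that $0<\sigma^2<\infty$. Then*
$$\mathbb E\,\big|n^{3/2}J_n-\mathcal J(a,b)\big|\longrightarrow0 .$$
*In particular, in the Casher–Lebowitz model,*
$$\lim_{n\to\infty}n^{3/2}\,\mathbb EJ_n=\frac{32\,\lambda\mu^2\,\Delta T}{\pi^{3/2}\sigma^3}\;\mathbb E\,\Phi(m_1,m_2).$$

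**Theorem 2.** *Assume in addition that all moments of $m_1$ are finite. Then there is $\epsilon>0$ such that*
$$\mathbb P\big(|n^{3/2}J_n-\mathcal J(a,b)|>n^{-\epsilon}\big)=O(n^{-2}).$$
*Hence $J_n=\mathcal J(a,b)\,n^{-3/2}+O(n^{-3/2-\epsilon})$ almost surely.*

Both theorems cover every distribution allowed in [1]. They also cover discrete distributions, such as a mixture of two isotopes, and masses that are not bounded away from $0$ or $\infty$.

For constant friction, Theorem 1 proves the prediction of [5] and identifies its constant:
$$A'=\frac{32}{\sqrt\pi}\int_0^\infty\frac{uK_1(u)}{\cosh u}\,du\approx17.3 .$$
In the Casher–Lebowitz model the rescaled current remains random in the limit, but only through the two end masses.

### Method

The function $\mathcal T$ consists of narrow resonances. In [1] they are resolved by bounds on the density of a random phase, which use the smoothness of the mass distribution. We average over the frequency instead. Identity (5) below writes $\mathcal T$ as a regular amplitude times the boundary value of a positive harmonic function, and that function contains all the resonances.

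Several tools have precedents.

- The phase–amplitude variables are those of [1, 7, 8]. Their diffusive limit is familiar from critical random Schrödinger operators [9].
- The unitary representation in Section 3 follows an idea of Furstenberg [12] and Shubin–Vakilian–Wolff [13].
- Section 7 is a version of the elimination of double resonances [10, 11].

Apart from (1), we use only textbook complex analysis and the inequalities of Hoeffding, Burkholder and Rosenthal (see [14] for the last two).

## 2. A factorization of the transmission

### Conventions

Replacing $(m_k,a,b)$ by $(m_k/\mu,a/\sqrt\mu,b/\sqrt\mu)$ multiplies both $J_n$ and $\mathcal J$ by $\sqrt\mu$. We therefore assume $\mu=1$ and put $\xi_k=m_k-1$.

From now on the chain has $n+2$ sites, labelled $0,\dots,n+1$. This does not affect the theorems. We always take $n$ large.

The symbols $\mathbb P_0$, $\mathbb E_0$ and $\|\cdot\|_r$ denote probability, expectation and $L^r$ norm conditional on the end masses $m_0,m_{n+1}$. Constants $c,C>0$ may depend on the mass distribution, the friction parameters and the order of a moment. They never depend on $n$ or on the end masses. Put
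$$\Theta=(1+m_0)^2(1+m_{n+1})^2 .$$
Then $\mathbb E\Theta<\infty$ and $a,b\le C\sqrt\Theta$.

### Transfer matrices

For $z\in\mathbb C$ define
$$\mathsf S(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad \mathsf M(s)=\begin{pmatrix}1&0\\-s&1\end{pmatrix},\quad A_k(z)=\mathsf S(z/2)\,\mathsf M(zm_k)\,\mathsf S(z/2),$$
and $Q_{j,k}=A_k\cdots A_{j+1}$, $Q_k=Q_{0,k}$. These matrices have determinant one, so $\|Q^{-1}\|=\|Q\|\ge1$. Define vectors $x_k,y_k\in\mathbb C^2$ for $0\le k\le n$ by
$$x_0=\mathsf S(z/2)\mathsf M(zm_0)\binom{z}{1-iaz},\quad x_k=A_kx_{k-1},$$
$$y_n=\mathsf S(z/2)\mathsf M(zm_{n+1})\binom{z}{1-ibz},\quad y_{k-1}=A_ky_k .$$

The flux $f(x)=\operatorname{Im}\big(x^{(1)}\overline{x^{(2)}}\big)$ satisfies
$$f(\mathsf S(s)x)=f(x)+|x^{(2)}|^2\operatorname{Im}s,\qquad f(\mathsf M(s)x)=f(x)+|x^{(1)}|^2\operatorname{Im}s. \tag{3}$$
Also $f(z,1-iaz)=\operatorname{Im}z+a|z|^2$. Hence the rational functions
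$$\zeta_k=x_k^{(1)}/x_k^{(2)},\qquad \zeta_k'=y_k^{(1)}/y_k^{(2)}$$
have positive imaginary part when $\operatorname{Im}z\ge0$ and $z\ne0$. For real $z=\omega$ we have $f(x_k)=a\omega^2$ and $f(y_k)=b\omega^2$.

Let $u,\tilde u$ solve the three-term recurrence of $G^{-1}$, starting from the left and right ends respectively, with $u_0=\tilde u_{n+1}=\omega$. Then
$$x_k=\Big(\frac{u_k+u_{k+1}}2,\frac{u_{k+1}-u_k}\omega\Big),\qquad y_k=\Big(\frac{\tilde u_k+\tilde u_{k+1}}2,\frac{\tilde u_k-\tilde u_{k+1}}\omega\Big).$$
The Wronskian formula gives
$$G_{0,n+1}=\frac{\omega^2}{u_{k+1}\tilde u_k-u_k\tilde u_{k+1}}=\frac{\omega}{x_k^{(1)}y_k^{(2)}+x_k^{(2)}y_k^{(1)}}.$$
Therefore, for every $k$,
$$\mathcal T=\frac{4\operatorname{Im}\zeta_k\operatorname{Im}\zeta_k'}{|\zeta_k+\zeta_k'|^2}\le1. \tag{4}$$

### The factorization

Put $w(\zeta)=(1+i\zeta)/(1-i\zeta)$ and $F_k=w(\zeta_k)w(\zeta_k')$. In the upper half-plane $|F_k|<1$, so
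$$P_k:=\operatorname{Re}\frac{1+F_k}{1-F_k}=\frac{(1+|\zeta_k'|^2)\operatorname{Im}\zeta_k+(1+|\zeta_k|^2)\operatorname{Im}\zeta_k'}{|\zeta_k+\zeta_k'|^2}$$
is positive and harmonic there. Since $(1+|\zeta_k|^2)/\operatorname{Im}\zeta_k=|x_k|^2/f(x_k)$, formula (4) becomes
$$\mathcal T(\omega)=\frac{4\omega^2\,P_k(\omega)}{|x_k|^2/a+|y_k|^2/b}. \tag{5}$$

From $(1+|\zeta|^2)/\operatorname{Im}\zeta=2(1+|w|^2)/(1-|w|^2)$ we also get
$$P_k\le\frac{1+|F_k|}{1-|F_k|}\le\frac{|x_k|^2}{f(x_k)}. \tag{6}$$

Finally, a nonnegative harmonic function $P$ on the upper half-plane and its boundary values satisfy
$$\frac1\pi\int_{\mathbb R}\frac{\eta\,P(t)}{(t-\omega)^2+\eta^2}\,dt\le P(\omega+i\eta). \tag{7}$$

## 3. High frequencies

**Lemma 3.** *We always have $\int_{\mathbb R}\mathcal T\le C$. Moreover,*
$$\mathbb E_0\int_{n^{-1/5}}^\infty\mathcal T\,d\omega\le Ce^{-cn^{1/5}}.$$

**Proof.** *Step 1: deterministic bounds.* Let $s>0$, and let $\Psi$ be a rational function mapping the upper half-plane into itself. Letting $\eta\to\infty$ in (7) gives
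$$\int_{\mathbb R}\operatorname{Im}\frac{-1}{s\omega+\Psi(\omega)}\,d\omega\le\frac\pi s. \tag{8}$$

Put $Y_0=ia-1/z$, put $Y_j=-1/(\zeta_{j-1}+z/2)$ for $j\ge1$, and put $Y_j'=-1/(\zeta_j'+z/2)$. Then $\zeta_j=z/2-1/(Y_j+zm_j)$.

The expression (4) is invariant under $(\zeta,\zeta')\mapsto(\zeta-s,\zeta'+s)$ for real $s$, and under $(\zeta,\zeta')\mapsto(-1/\zeta,-1/\zeta')$. Hence
$$\mathcal T=\frac{4\operatorname{Im}Y_j\operatorname{Im}Y_j'}{|Y_j+Y_j'+\omega m_j|^2}\le4\operatorname{Im}Y_j\cdot\operatorname{Im}\frac{-1}{Y_j+Y_j'+\omega m_j}. \tag{9}$$
Taking $j=0$ and using (8) gives $\int\mathcal T\le4\pi a/m_0$.

On the real axis $\operatorname{Im}\zeta_0\le1/a$, and $\zeta_0+\zeta_0'-z$ preserves the upper half-plane. So (4) and (8) also give $\int\mathcal T\le4\pi/a$. This proves the first claim for both friction conventions.

*Step 2: a spectral gap.* Fix $\omega>0$. The group $SL_2(\mathbb R)$ acts on the line by Möbius maps, and unitarily on $L^2(\mathbb R)$ by
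$$\mathcal U(g)\phi=|(g^{-1})'|^{1/2}\,\phi\circ g^{-1}.$$
Put $\Pi=\mathbb E\,\mathcal U(A_1(\omega))$. We claim that
$$\|\Pi^2\|\le1-c\min(1,\omega^4). \tag{10}$$

Let $\mathsf M'(s)=\mathsf S(-\omega)\mathsf M(s)\mathsf S(\omega)$, and put
$$\mathcal K=\mathbb E\,\mathcal U(\mathsf M(\omega m_1)),\qquad \mathcal K'=\mathbb E\,\mathcal U(\mathsf M'(\omega m_1)).$$
Then $\|\Pi^2\|=\|\mathcal K'\mathcal K\|$. Take a unit vector $\phi_0$, put $\phi=\mathcal K\phi_0$, and write $\|\mathcal K'\phi\|^2=1-\delta$.

Let $D=m_1-m_2$. The contraction $\mathcal K$ commutes with every $\mathcal U(\mathsf M(s))$, so
$$\mathbb E\|\mathcal U(\mathsf M(\omega D))\phi-\phi\|^2\le\mathbb E\|\mathcal U(\mathsf M(\omega D))\phi_0-\phi_0\|^2=2(1-\|\phi\|^2).$$
Similarly,
$$\mathbb E\|\mathcal U(\mathsf M'(\omega D))\phi-\phi\|^2=2(\|\phi\|^2-1+\delta).$$
The right sides add up to $2\delta$. Fix $d_0>0$ with $\mathbb P(|D|\ge d_0)>0$. There is then a number $d$ with $|d|\ge d_0$ such that both $\mathsf M(\omega d)$ and $\mathsf M'(\omega d)$ move $\phi$ by at most $C\sqrt\delta$. Put $k=\lceil3/(\omega^2d_0)\rceil$. Their $k$-th powers $g,g'$ move $\phi$ by at most $Ck\sqrt\delta$.

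In the coordinate $t'=1+\omega/t$ on the projective line, $\mathsf M(s)$ translates $t'$ by $-\omega s$, and $\mathsf M'(s)$ translates $1/t'$ by $\omega s$. Let $E=\{|t'|\le1\}$ and $E'=\{|1/t'|\le1\}$. Then $E,gE,g^2E$ are disjoint, and so are $E',g'E',g'^2E'$.

The measure $|\phi|^2dt$ is invariant under $g$ and $g'$ up to an error $Ck\sqrt\delta$ in total variation. It therefore gives each of $E,E'$ mass at most $1/3+Ck\sqrt\delta$. These two sets cover the line, so
$$1-\delta\le\|\phi\|^2\le 2/3+Ck\sqrt\delta.$$
Thus $\delta\ge c/k^2$, which proves (10).

The unit vectors $\phi_\zeta(t)=(\operatorname{Im}\zeta/\pi)^{1/2}|t-\zeta|^{-1}$ satisfy $\mathcal U(g)\phi_\zeta=\phi_{g\zeta}$. By residues,
$$\langle\phi_\zeta,\phi_{-\overline{\zeta'}}\rangle\ge\frac{\sqrt{\operatorname{Im}\zeta\operatorname{Im}\zeta'}}\pi\Big|\int\frac{dt}{(t-\zeta)(t+\zeta')}\Big|=\frac{2\sqrt{\operatorname{Im}\zeta\operatorname{Im}\zeta'}}{|\zeta+\zeta'|}.$$
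At $(\zeta_n,\zeta_n')$ the right side is $\sqrt{\mathcal T}\ge\mathcal T$. Hence, for $j\le n/2$ and $\omega\ge n^{-1/5}$,
$$\mathbb E_0[\mathcal T(\omega)\mid m_1,\dots,m_j]\le\|\Pi^{n-j}\|\le Ce^{-cn^{1/5}}. \tag{11}$$

*Step 3: integration.* Let $j\ge1$ be the first index with $m_j\ge1$. By Step 1, the event that there is no such $j\le n/2$ contributes at most $Ce^{-cn}$.

Otherwise, condition on $j$ and on $m_1,\dots,m_j$, and let $\delta>0$. The set $\{\omega:\operatorname{Im}Y_j>\delta\}$ is now fixed, and has measure at most $2\pi/\delta$ by (8). Use (11) on this set, and (8)–(9) off it. The expected integral is at most
$$C\delta^{-1}e^{-cn^{1/5}}+4\pi\delta.$$
Optimizing in $\delta$ finishes the proof. ∎

## 4. Estimates at small frequency

### Growth of transfer matrices

**Lemma 4.** *Let $|z|\le1$, let $0\le j\le k\le n$, and let $p\ge1$ be an integer.*

(i) *If $p=1$, or if all moments are finite, then*
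$$\mathbb E\|Q_{j,k}(z)\|^{2p}\le C\exp\big(C(k-j)(|\operatorname{Im}z|+|z|^2)\big).$$

(ii) *Assume only finite variance, and fix $V$. For $|z|\le2V/\sqrt n$ and $|\operatorname{Im}z|\le3/n$,*
$$\mathbb E\big[\|Q_{j,k}(z)\|^{2p};\ \max_{1\le i\le n}m_i\le\sqrt n\big]\le C(V,p).$$

**Proof.** We have
$$A_1=I+z\begin{pmatrix}0&1\\-m_1&0\end{pmatrix}+O\big(|z|^2(1+m_1)\big).$$
For a unit vector $x$, write $|A_1x|^2=1+Y$, and put $s=|z|(1+m_1)$. Then $Y\ge-1$ and $|Y|\le C(s+s^2)$. The mean of the displayed matrix is real and antisymmetric, so
$$|\mathbb EY|\le C(|\operatorname{Im}z|+|z|^2).$$

In case (i), it follows that $\mathbb E(1+Y)^p\le1+C(|\operatorname{Im}z|+|z|^2)$.

In case (ii), $s$ is bounded on $\{m_1\le\sqrt n\}$, so $(1+Y)^p\le1+pY+C(V,p)s^2$ there. On the complement, $0\le1+pY+pm_1^2/n$. Hence
$$\mathbb E[(1+Y)^p;\,m_1\le\sqrt n]\le1+C(V,p)/n.$$

In both cases, iterate using independence and apply the result to the two basis vectors. ∎

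### Local mass of the resonances

Put $\hat m_j=\min(1,m_j)$. Let $\mathcal G$ be the event that the average of $\hat m_j$ is at least $\frac12\mathbb E\hat m_1$ on every block of at least $n^{1/3}$ consecutive indices in $[1,n]$. By Hoeffding's inequality,
$$\mathbb P(\mathcal G^c)\le Ce^{-cn^{1/3}}.$$
For integers $n^{1/3}\le h\le k\le n$ and real $|\omega|\le1/2$, put
$$W_{k,h}(\omega)=\frac1h\sum_{j=k-h}^{k-1}\|Q_{j,k}(\omega+i/h)\|^2\ \ge1 .$$

**Lemma 5.** *On $\mathcal G$,*
$$\frac{1+|F_k|}{1-|F_k|}(\omega+i/h)\le CW_{k,h}(\omega),\qquad \int_{|t-\omega|\le1/h}P_k(t)\,dt\le\frac Ch\,W_{k,h}(\omega).$$

**Proof.** Take $z=\omega+i/h$. By (3),
$$f(x_j)-f(x_{j-1})\ge\frac1h\Big(\tfrac12|x_{j-1}^{(2)}|^2+m_j\big|x_{j-1}^{(1)}+\tfrac z2x_{j-1}^{(2)}\big|^2\Big)\ge\frac{\hat m_j}{3h}|x_{j-1}|^2 .$$
Sum over $k-h<j\le k$ and apply Cauchy–Schwarz:
$$\frac{f(x_k)}{|x_k|^2}\ge\frac1{3h}\sum_j\frac{\hat m_j}{\|Q_{j-1,k}\|^2}\ge\frac{(\sum_j\hat m_j)^2}{3h\sum_j\|Q_{j-1,k}\|^2}\ge\frac c{W_{k,h}} .$$
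Now use (6) and (7). ∎

For real $|\omega|\le1$ we have
$$|x_0|^2\ge c\big(\omega^2+(1-m_0\omega^2)^2\big)\ge \frac{c}{1+m_0},$$
and similarly for $y_n$. Thus
$$a/|x_0|^2\le C(1+m_0)^2,\qquad b/|y_n|^2\le C(1+m_{n+1})^2. \tag{12}$$

Let $n^{1/3}\le h\le n/2$, and let $I\subset[0,2R]\subset[0,1/2]$ be an interval of length at most $1/h$, with midpoint $\omega_I$. Put $W_I=W_{n,h}(\omega_I)$, and let $W_I'$ be the same quantity for the reflected chain.

Apply (5), (12) and Lemma 5 at each end of the chain, and take the geometric mean of the two bounds. This gives
$$\int_I\mathcal T\le CR^2h^{-1}\sqrt{\Theta\,W_IW_I'}\qquad\text{on }\mathcal G. \tag{13}$$
The variables $W_I$ and $W_I'$ are independent, since they involve disjoint sets of masses.

### Phase and amplitude

For real $|\omega|\le1$, write $\omega=2\sin(\kappa/2)$ with $|\kappa|\le\pi/3$, and put
$$\varepsilon=\tan(\kappa/2)=\omega/2+O(\omega^3).$$
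Given a real vector $v_0\ne0$, define
$$v_k=Q_k(\omega)v_0,\qquad\psi_k=v_k^{(2)}+\frac{i\,v_k^{(1)}}{\cos(\kappa/2)},\qquad q_k=e^{-i\kappa}\,\overline{\psi_k}/\psi_k .$$
Direct multiplication gives
$$\psi_{k+1}=e^{i\kappa}\psi_k\big(1+i\varepsilon\xi_{k+1}(1-q_k)\big).$$
Put $\Sigma_k=\xi_1+\dots+\xi_k$ and $l(t,q)=\log(1+it(1-q))-it$, with the principal logarithm. Then
$$\psi_k=\psi_0\exp\big(L_k+ik\kappa+i\varepsilon\Sigma_k\big),\qquad L_k=\sum_{j<k}l(\varepsilon\xi_{j+1},q_j). \tag{14}$$

For $q=e^{-2i\theta}$ and real $t$, the number $|1+it(1-q)|=|e^{i\theta}-2t\sin\theta|$ is the length of a sheared unit vector. It therefore lies between $(1+2|t|)^{-1}$ and $1+2|t|$. In particular, $l(t,q)=-itq+O(t^2)$ for all real $t$.

**Lemma 6.** *For sufficiently small $\omega>0$, all $k$, and all deterministic $x\in\mathbb C^2\setminus\{0\}$,*
$$\mathbb E\,\frac{|x|}{|Q_k(\omega)x|}\le Ce^{-k\sigma^2\omega^2/20}.$$

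**Proof.** Passing to the larger of the real and imaginary parts, we may assume that $x=v_0$ is real. Uniformly in real $t$ and $|q|=1$,
$$|1+it(1-q)|^{-1}=1-t\operatorname{Im}q+t^2\big(-\tfrac14+\operatorname{Re}(q-\tfrac34q^2)\big)+O\big(\min(t^2,|t|^3)\big).$$
At $t=\varepsilon\xi_1$ the remainder has expectation $o(\omega^2)$, by dominated convergence.

Define the corrector
$$\phi(q)=\sigma^2\varepsilon^2\operatorname{Re}\Big(\frac q{1-e^{-2i\kappa}}-\frac34\,\frac{q^2}{1-e^{-4i\kappa}}\Big).$$
Its coefficients are $O(\omega)$, and
$$\phi(q)-\phi(e^{-2i\kappa}q)=\sigma^2\varepsilon^2\operatorname{Re}(q-\tfrac34q^2).$$

Let $\mathcal F_k$ be generated by $m_1,\dots,m_k$. A first-order expansion in the centred variable $\varepsilon\xi_{k+1}$ gives
$$\mathbb E\Big[\frac{|\psi_k|}{|\psi_{k+1}|}\phi(q_{k+1})\,\Big|\,\mathcal F_k\Big]=\phi(e^{-2i\kappa}q_k)+O(\omega^3).$$
Thus $Z_k=(1+\phi(q_k))/|\psi_k|$, which is comparable to $|v_k|^{-1}$, satisfies
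$$\mathbb E[Z_{k+1}\mid\mathcal F_k]=\big(1-\sigma^2\omega^2/16+o(\omega^2)\big)Z_k$$
with a uniform error term. Iterating proves the lemma. ∎

## 5. Self-averaging over frequencies

We treat two regimes in parallel.

- **(A)** The variance is finite, $r=1$, and $R\le V/\sqrt n$ with $V$ fixed.
- **(B)** All moments are finite, $r\ge4$ is fixed, and $R\le2\log n/\sqrt n$.

Call a complex measure $\alpha$ on $[-R,R]$ *diffuse* if its total variation is at most $1$ and $|\alpha|(I)\le n^{-1/10}$ for every interval $I$ of length $n^{-5/8}$. Multiplication by a function of modulus at most one preserves this property.

Let $\mathcal N$ be a standard normal variable. For a function $\phi$ on $\mathbb R$, write
$$\tilde\phi(\tau)=\mathbb E\,\phi(\tau+\sqrt\tau\,\mathcal N),\qquad\|\phi\|_*=\sum_{j=0}^6\int|\phi^{(j)}|.$$

**Lemma 7.** *Let $\ell\le n$ and $\tau=\tau(\omega)=\ell\sigma^2\varepsilon^2/2$. Let $\alpha$ be a deterministic diffuse measure, and let $v_0(\omega)$ be deterministic nonzero real vectors, measurable in $\omega$. For $\phi\in C_c^\infty(\mathbb R)$ and $p\in\mathbb Z$,*
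$$\Big\|\int\Big[\phi(\operatorname{Re}L_\ell)\,e^{2ip\operatorname{Im}L_\ell}-\tilde\phi(\tau)\,e^{-2p^2\tau}\Big]d\alpha\Big\|_r\le\delta_n(1+|p|)^4\|\phi\|_* .$$
*Here $\delta_n$ does not depend on $\ell,\alpha,v_0,\phi,p$. In regime (A), $\delta_n\to0$. In regime (B), $\delta_n=C_rn^{-1/25}$.*

**Proof.** For $\beta\in\mathbb C$ put
$$B=1+|\beta|,\qquad \mathbf e(w)=e^{i\operatorname{Re}(\bar\beta w)},\qquad c_0=\tfrac12\big(i\operatorname{Re}\beta-\tfrac12|\beta|^2\big),\qquad\varphi=e^{\sigma^2\varepsilon^2c_0}.$$
By Fourier inversion with $\beta=s+2ip$, it suffices to prove
$$\Big\|\int\big(\mathbf e(L_\ell)-\varphi^\ell\big)\,d\alpha\Big\|_r\le B^4\delta_n.$$

*Step 1: decomposition.* Taylor's formula for $|t|\le1/4$, and a trivial bound otherwise, give
$$\mathbf e(l(t,q))=1+t\,c_1(q)+t^2c_2(q)+O\big(B^3\min(t^2,|t|^3)\big),$$
where
$$c_1=i\operatorname{Im}(\bar\beta q),\qquad c_2=\tfrac i2\operatorname{Re}\big(\bar\beta(1-q)^2\big)-\tfrac12\big(\operatorname{Im}(\bar\beta q)\big)^2 .$$
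Both $c_1$ and $c_2-c_0$ are linear combinations of $q^{\pm1},q^{\pm2}$, with coefficients $O(B)$ and $O(B^2)$ respectively. Also $\varphi=1+\sigma^2\varepsilon^2c_0+O(B^4R^4)$.

Put $U_k=\mathbf e(L_k)\varphi^{\ell-k-1}$, so that $|U_k|\le1$. Telescoping gives
$$\mathbf e(L_\ell)-\varphi^\ell=\sum_{k<\ell}U_k\big(\mathbf e(l(\varepsilon\xi_{k+1},q_k))-\varphi\big).$$
Its integral is $E_1+E_2+E_3+E_4$, where
$$E_1=\sum_{k<\ell}\xi_{k+1}\int\varepsilon U_kc_1(q_k)\,d\alpha,\qquad E_2=\sigma^2\sum_{k<\ell}\int\varepsilon^2U_k\big(c_2(q_k)-c_0\big)\,d\alpha,$$
$$E_3=\sum_{k<\ell}(\xi_{k+1}^2-\sigma^2)\int\varepsilon^2U_kc_2(q_k)\,d\alpha,$$
$$|E_4|\le CB^4\sum_{k=1}^n\big(\min(R^2\xi_k^2,R^3|\xi_k|^3)+R^4\big).$$

*Step 2: oscillation.* Let $j\in\{\pm1,\pm2\}$, let $\alpha'$ be any deterministic diffuse measure, and put $g_k=\int U_kq_k^j\,d\alpha'$. We claim that
$$\Big\|\frac1n\sum_{k<\ell}|g_k|^2\Big\|_r\le CB^2n^{-1/10}. \tag{15}$$

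Split the indices into blocks of length $h=\lceil n^{3/4}\rceil$, the last possibly shorter. In the block starting at $k_0$, put
$$g_k^0=\int U_{k_0}q_{k_0}^j\,e^{-2ij(k-k_0)\kappa}\,d\alpha' .$$
Expanding the square and summing a geometric series gives the deterministic bound
$$\sum_{k=k_0}^{k_0+h-1}|g_k^0|^2\le\iint\min\Big(h,\frac C{|\omega-\omega'|}\Big)\,d|\alpha'|\,d|\alpha'|\le C\big(hn^{-1/10}+n^{5/8}\big)\le Chn^{-1/10}.$$

By (14), the integrands of $g_k$ and $g_k^0$ differ by at most
$$C\big(B|L_k-L_{k_0}|+R|\Sigma_k-\Sigma_{k_0}|+B^2R^2h\big).$$
Use $l(t,q)=-itq+O(t^2)$, together with orthogonality of martingale increments in (A) and Burkholder's inequality in (B). This gives
$$\|g_k-g_k^0\|_r\le CB^2(R\sqrt h+R^2h)\le CB^2n^{-1/10}.$$
Since $|g_k|,|g_k^0|\le1$, we have $|g_k|^2\le|g_k^0|^2+2|g_k-g_k^0|$. Summing proves (15).

*Step 3: the four terms.* Apply (15) to $(\varepsilon/R)\alpha$ and $(\varepsilon/R)^2\alpha$. The predictable quadratic variation of the martingale $E_1$ satisfies
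$$\|\langle E_1\rangle\|_r\le CB^4nR^2n^{-1/10}.$$
By Cauchy–Schwarz,
$$\|E_2\|_r\le CB^3nR^2n^{-1/20}.$$

In regime (A), $nR^2$ is bounded, so these estimates handle $E_1$ and $E_2$. Dominated convergence handles $E_4$. For $E_3$, split $\xi_k^2-\sigma^2$ into a bounded centred part and a part of $L^1$ norm at most $\eta$. This gives
$$\|E_3\|_1\le CB^2R^2(C_\eta\sqrt n+\eta n),$$
and $\eta>0$ is arbitrary.

In regime (B), use Rosenthal's inequality for a martingale $E$:
$$\|E\|_r\le C_r\|\langle E\rangle\|_{r/2}^{1/2}+C_r\Big(\sum_k\|\Delta E_k\|_r^r\Big)^{1/r}.$$
It gives
$$\|E_1\|_r\le CB^2\big(n^{-1/20}\log n+Rn^{1/4}\big),\qquad\|E_3\|_r\le CB^2R^2\sqrt n.$$
Also $\|E_4\|_r\le CB^4nR^3$. All four terms are therefore $O(B^4n^{-1/25})$. ∎

From now on we assume, as we may, that $\delta_n\ge n^{-1/25}$.

## 6. The main term

Let $V\ge4$ be fixed in regime (A), and let $4\le V\le\sqrt{\log n}$ in regime (B). Put $R=V/\sqrt n$. Fix a smooth even function $0\le\chi\le1$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Define
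$$H(u)=\frac1{e^{2u}/a+1/b},\qquad X=n^{3/2}\int_0^\infty\chi(\omega/R)\,\mathcal T\,d\omega,$$
$$X_V=4\int_0^\infty t^2\chi(t/V)\,\tilde H(\sigma^2t^2/8)\,dt .$$
Let $X_\infty$ be the last expression without the cutoff.

Since $H(u)\le\frac12\sqrt{ab}\,e^{-u}$, we have $\tilde H(\tau)\le\frac12\sqrt{ab}\,e^{-\tau/2}$. Hence
$$X_\infty\le C\sqrt\Theta,\qquad 0\le X_\infty-X_V\le C\sqrt\Theta\,e^{-cV^2}. \tag{16}$$
The classical formula $\int_0^\infty e^{-u^2/(2\tau)-\tau/2}\,d\tau=2|u|K_1(|u|)$ gives
$$X_\infty=\frac{32\sqrt2}{\sigma^3}\int_0^\infty\sqrt\tau\,\tilde H(\tau)\,d\tau=\frac{64}{\sqrt\pi\,\sigma^3}\int_{\mathbb R}e^uH(u)\,|u|K_1(|u|)\,du=\frac{64\,\Phi(a,b)}{\sqrt\pi\,\sigma^3}. \tag{17}$$
Thus $\mathcal J(a,b)=\frac{\Delta T}{2\pi}X_\infty$.

In this section $M$ denotes a deterministic bound that may change from line to line. In regime (A) it is a constant $C(V)$. In regime (B) it has the form $C_re^{C_rV^2}$. Put
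$$\mathcal E=\mathcal G\cap\Big\{\max_{1\le k\le n}m_k\le\sqrt n\Big\}.$$

**Proposition 8.** *If $\Theta\le n^{1/4}$, then for every integer $N\ge1$,*
$$\|\mathbf 1_{\mathcal E}(X-X_V)\|_r\le\Theta^2M\,(N^{-1}+N^9\delta_n).$$

**Proof.** The measure $d\alpha_0=R^{-3}\omega^2\chi(\omega/R)\,d\omega$ is diffuse. Write $F=F_n$ and
$$\mathsf H=\big(|x_n|^2/a+|y_n|^2/b\big)^{-1}.$$
Since $\mathcal T$ is even, (5) gives
$$\frac X{2V^3}=\int\mathsf HP_n\,d\alpha_0=\int\mathsf H\,d\alpha_0+2\operatorname{Re}\sum_{p\ge1}\int\mathsf HF^p\,d\alpha_0. \tag{18}$$
The interchange of sum and integral is justified because $\omega^2\mathsf H\le1-|F|$ by (6).

For $|z|\le2R$, both $x_0$ and $y_n$ equal $(0,1)^{\mathsf T}+O(\Theta R)$, and $\Theta R\to0$. In particular $\mathsf H\le Cb$. All errors below are errors in (18), measured in $L^r$ on $\mathcal E$.

*Step 1: truncating the series.* For integers $|j|\le nR+1$ put
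$$\mathsf K_j=\sup_{|z-j/n|\le2/n}\|Q_n(z)\|,\qquad W_j=W_{n,n}(j/n).$$
By subharmonicity, any positive power of $\mathsf K_j$ is at most a constant times the average of the same power of $\|Q_n\|$ over $|z-j/n|\le3/n$. Lemma 4 therefore gives
$$\|\mathbf 1_{\mathcal E}\,\mathsf K_j^8W_j^2\|_r\le M. \tag{19}$$

Work in the variable $s=n\omega-j\in[-1,1]$. By Cauchy's estimates, $x_n$ and its first two derivatives are $O(\mathsf K_j)$, while $y_n$ and its first two derivatives are $O(1)$. Also $|x_n|\ge c/\mathsf K_j$ and $|y_n|\ge c$. The first two derivatives of $1/\mathsf H$ are thus $O(\mathsf K_j^4/\mathsf H)$, and so
$$\|\mathsf H\|_{C^2[-1,1]}\le Cb\,\mathsf K_j^8.$$
In the same variable, Lemma 5 and the Schwarz–Pick lemma give
$$|F(s+it)|\le e^{-ct/W_j}\qquad(|s|\le1,\ 0<t\le1).$$

Let $g\in C_c^2(-1,1)$. Differentiating $\int(g+itg')(s)\,F^p(s+it)\,ds$ in $t$ and integrating by parts in $s$, we obtain
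$$\int gF^p\,ds=\int(g+ig')(s)F^p(s+i)\,ds-\int_0^1t\int g''(s)F^p(s+it)\,ds\,dt .$$
Hence $|\int gF^p\,ds|\le C\|g\|_{C^2}W_j^2/p^2$.

Apply this with a smooth partition of unity $\sum_j\rho(n\omega-j)=1$, where $\rho\in C_c^\infty(-1,1)$. The density of $\alpha_0$ and its first two derivatives in $s$ are $O(1/R)$. Therefore
$$\Big|\int\mathsf HF^p\,d\alpha_0\Big|\le\frac{Cb}{p^2}\cdot\frac1{nR}\sum_j\mathsf K_j^8W_j^2 .$$
By (19), dropping the terms $p>N$ from (18) costs at most $bM/N$.

*Step 2: passing to a real solution.* Take $v_0=(0,1)^{\mathsf T}$, so that $\psi_0=1$. Put $\eta=\Theta R\|Q_n(\omega)\|^2$. Then $|x_n-v_n|\le C\eta|v_n|$. Moreover,
$$w(\zeta_n)=\frac{x_n^{(2)}+ix_n^{(1)}}{x_n^{(2)}-ix_n^{(1)}},\qquad w(\zeta_n')=1+O(\Theta R).$$
It follows that
$$\big|\mathsf HF^p-H(\operatorname{Re}L_n)\,(\psi_n/\overline{\psi_n})^p\big|\le Cb(1+p)\eta .$$
For small $\eta$ this follows from the preceding estimates. Otherwise it holds because both terms are $O(b)$.

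Let $H_N$ be $H$ times a smooth cutoff with values in $[0,1]$ and uniformly bounded derivatives, equal to $1$ on $[-N,N]$ and to $0$ outside $[-N-1,N+1]$. Each derivative of $H$ is $O(b)$, so $\|H_N\|_*\le CbN$.

Since $|\operatorname{Re}L_n|\le1+\log\|Q_n\|$, replacing $H$ by $H_N$ changes each integrand by at most $Cbe^{-N}\|Q_n\|$.

By (14), the $p$-th integral in (18), for $0\le p\le N$, may therefore be replaced by $I_p(\Sigma_n)$, where
$$I_p(S)=\int H_N(\operatorname{Re}L_n)\,e^{2ip\operatorname{Im}L_n}\,e^{2ip(n\kappa+\varepsilon S)}\,d\alpha_0 .$$
The total cost is at most $bM(N^2\Theta R+N^{-1})$.

*Step 3: the terms $1\le p\le N$.* On the event $|\Sigma_n|>N^2\sqrt n$, their sum is at most $Nb\le b|\Sigma_n|/(N\sqrt n)$ in modulus. This has $L^r$ norm $O(b/N)$.

For deterministic $|S|\le N^2\sqrt n$ and $\tau=n\sigma^2\varepsilon^2/2$, put
$$I_p^0(S)=\int\tilde H_N(\tau)\,e^{-2p^2\tau}\,e^{2ip(n\kappa+\varepsilon S)}\,d\alpha_0 .$$
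Lemma 7 gives
$$\|(I_p-I_p^0)(S)\|_r\le CbN^5\delta_n,\qquad\|\partial_S(I_p-I_p^0)(S)\|_r\le CbN^6R\,\delta_n .$$
Integrating the derivative in $S$ yields
$$\Big\|\sup_{|S|\le N^2\sqrt n}|I_p(S)-I_p^0(S)|\Big\|_r\le bMN^8\delta_n .$$

To bound $I_p^0$, integrate by parts once against $e^{2ipn\kappa}$. We have
$$|\tilde H_N'|\le\sup|H_N'|+\tfrac12\sup|H_N''|\le Cb.$$
So the rest of the integrand, divided by $\kappa'$, has total variation at most $CbR^{-1}(p^2V^2+pN^2V)$. Hence $|I_p^0(S)|\le bMN^2/\sqrt n$.

Altogether, the terms $1\le p\le N$ contribute at most $bM(N^{-1}+N^9\delta_n)$.

*Step 4: the term $p=0$.* By Lemma 7, $I_0$ equals $\int\tilde H_N(\tau)\,d\alpha_0$ up to an error $CbN\delta_n$. Next,
$$|\tilde H_N(\tau)-\tilde H(\tau)|\le b(\tau+\sqrt\tau)/N\le bM/N.$$
Finally, $\tau=n\sigma^2\omega^2/8+O(V^4/n)$ and $|\tilde H'|\le Cb$. The substitution $t=\omega\sqrt n$ gives
$$2V^3\int\tilde H(n\sigma^2\omega^2/8)\,d\alpha_0=X_V.$$
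Adding the errors and using $b\le C\Theta$ proves the proposition. ∎

## 7. Intermediate frequencies

**Proposition 9.**

(i) *Under finite variance, for $2n^{-1/2}\le R\le n^{-1/5}$,*
$$\mathbb E_0\Big[\mathbf 1_{\mathcal G}\int_R^{2R}\mathcal T\Big]\le C\Theta R^3e^{-cnR^2}.$$

(ii) *Suppose all moments are finite. For every $\epsilon_0>0$ there is $\epsilon_1>0$ such that, uniformly for $\epsilon_0\log n\le nR^2\le\log^2n$,*
$$\mathbb P\Big(\int_R^{2R}\mathcal T>n^{-3/2-\epsilon_1}\Big)=O(n^{-3}).$$

**Proof.** Put
$$\ell=\lfloor n/2\rfloor,\qquad h=\lfloor R^{-2}\rfloor,\qquad\Lambda=2e^{\ell\sigma^2R^2/40}.$$
Then $n^{1/3}\le h\le\ell$. Define closed subsets of $[R,2R]$ by
$$\mathcal B=\{\omega:|x_\ell|\le\Lambda|x_0|\},\qquad\mathcal B'=\{\omega:|y_{n-\ell}|\le\Lambda|y_n|\}.$$
Under $\mathbb P_0$ they depend on disjoint halves of the chain. By Lemma 6, for each fixed $\omega$,
$$\mathbb P_0(\omega\in\mathcal B)+\mathbb P_0(\omega\in\mathcal B')\le C/\Lambda. \tag{20}$$

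Divide $[R,2R]$ into $\lceil Rh\rceil=O(1/R)$ equal closed intervals, called windows. Each has length at most $1/h$ and comparable to $R^2$. Call a window *bad* if it meets $\mathcal B\cap\mathcal B'$, and let $N_{\rm bad}$ be the number of bad windows.

Off $\mathcal B$, use (5) with $k=\ell$. Off $\mathcal B'$, use it with $k=n-\ell$. On bad windows, use (13). With (12) and Lemma 5, this gives on $\mathcal G$
$$\int_R^{2R}\mathcal T\le\frac{C\Theta R^4}{\Lambda^2}\sum_I\big(W_{\ell,h}+W_{n-\ell,h}\big)(\omega_I)+CR^4\sum_{I\text{ bad}}\sqrt{\Theta W_IW_I'}. \tag{21}$$
By Lemma 4(i), every $W$ here has bounded mean. Under the hypothesis of (ii), it has bounded moments of every order.

*Counting bad windows.* On the real axis, $|x_\ell|^2-\Lambda^2|x_0|^2$ is a polynomial $g(\omega)$, and $|g(0)|=\Lambda^2-1\ge\frac34\Lambda^2$. Since $\|A_k(z)\|\le e^{|z|(1+m_k)}$, on the disc $|z|\le4R$ we have
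$$|g(z)|\le C\Theta^2\Lambda^2\exp\Big(8R\sum_{k=1}^\ell(1+m_k)\Big).$$
Let $\mathcal Z$ consist of the zeros of $g$ in $[R,2R]$ and the endpoints of all windows. Jensen's formula, together with $1/R\le nR$, gives
$$\#\mathcal Z\le C\Big(\log\Theta+R\sum_{k=1}^\ell(1+m_k)\Big). \tag{22}$$
Define $\mathcal Z'$ in the same way from the right half of the chain.

Let $I$ be a bad window, and consider the leftmost point of $I\cap\mathcal B\cap\mathcal B'$. Either it is an endpoint of $I$, or one of the two defining inequalities is an equality there. Thus
$$\text{every bad window meets }(\mathcal Z\cap\mathcal B')\cup(\mathcal Z'\cap\mathcal B). \tag{23}$$

*Proof of (i).* Under $\mathbb P_0$, the set $\mathcal Z$ is independent of $\mathcal B'$, and $\mathcal Z'$ is independent of $\mathcal B$. A point lies in at most two windows. So (20), (22) and (23) give
$$\mathbb E_0N_{\rm bad}\le C\Theta\,nR/\Lambda.$$
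By Cauchy–Schwarz and the independence of $W_I$ and $W_I'$,
$$\mathbb E_0\sum_{I\text{ bad}}\sqrt{W_IW_I'}\le(\mathbb E_0N_{\rm bad})^{1/2}\Big(\sum_I\mathbb EW_I\,\mathbb EW_I'\Big)^{1/2}\le C\sqrt{\Theta n/\Lambda}.$$
The expectation of the right side of (21) is therefore at most
$$C\Theta R^3\Big(\Lambda^{-2}+\sqrt{nR^2/\Lambda}\Big).$$
This proves (i).

*Proof of (ii).* Fix a small $\delta\in(0,1/4)$. By Markov's inequality with high moments, the following all hold outside an event of probability $O(n^{-3})$:

- the event $\mathcal G$ occurs;
- $\Theta$ and every $W$ in (21) are at most $n^\delta$;
- $\#\mathcal Z$ and $\#\mathcal Z'$ are at most $n^{1/2+\delta}$.

Condition on the end masses and on $m_1,\dots,m_\ell$, with $\Theta\le n^\delta$ and $\#\mathcal Z\le n^{1/2+\delta}$. Call a window *crowded* if it contains more than $n^{1/100}$ points of $\mathcal Z$. There are at most $2n^{1/2+\delta-1/100}$ crowded windows.

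Let $\alpha$ give mass $n^{-1/2-\delta}$ to each point of $\mathcal Z$ that lies in a window which is not crowded. An interval of length $n^{-5/8}$ meets $O(n^{3/8})$ windows. Since $\frac38+\frac1{100}-\frac12<-\frac1{10}$, the measure $\alpha$ is diffuse.

We apply Lemma 7, with $2R$ in place of $R$, to the masses $m_n,m_{n-1},\dots,m_{n-\ell+1}$ and the initial vectors $v_0=\operatorname{Re}y_n(\omega)$. Since $y_n=(0,1)^{\mathsf T}+o(1)$, we have $\operatorname{Re}L_\ell\le\log\Lambda+1$ on $\mathcal B'$.

Choose a smooth function $0\le\phi\le1$ that equals $1$ on $[\log\Lambda+2,\log^3n]$, vanishes outside $(\log\Lambda+1,\log^3n+1)$, and has $\|\phi\|_*\le C\log^3n$. On $[R,2R]$ we have $5\log(\Lambda/2)\le\tau\le C\log^2n$. The exponential Markov inequality gives
$$1-\tilde\phi(\tau)\le C\Lambda e^{-\tau/2}+e^{3\tau/2-\log^3n}\le C/\Lambda.$$
Now take $p=0$ and $r$ large in Lemma 7. With conditional probability $1-O(n^{-3})$,
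$$\alpha(\mathcal B')\le\int\big(1-\phi(\operatorname{Re}L_\ell)\big)\,d\alpha\le C/\Lambda+n^{-1/30}.$$

The same argument applies with left and right exchanged. By (23), with probability $1-O(n^{-3})$,
$$N_{\rm bad}\le Cn^{1/2+\delta}\big(n^{-1/100}+\Lambda^{-1}\big).$$
Then (21) gives
$$\int_R^{2R}\mathcal T\le Cn^{-3/2+3\delta}\big(n^{-1/100}+\Lambda^{-1}\big).$$
Since $\Lambda\ge n^{c\epsilon_0}$, a sufficiently small $\delta$ proves (ii). ∎

## 8. Proofs of the theorems

Put $X^{\rm tot}=n^{3/2}\int_0^\infty\mathcal T$. By (1) and (17), we must compare $X^{\rm tot}$ with $X_\infty$. With $R_j=2^{j-1}V/\sqrt n$,
$$0\le X^{\rm tot}-X\le n^{3/2}\sum_{j\ge0:\ R_j\le n^{-1/5}}\int_{R_j}^{2R_j}\mathcal T+n^{3/2}\int_{n^{-1/5}}^\infty\mathcal T. \tag{24}$$

**Proof of Theorem 1.** Fix $V\ge4$. By (24), Proposition 9(i), Lemma 3 and the bound on $\mathbb P(\mathcal G^c)$,
$$\limsup_{n\to\infty}\mathbb E|X^{\rm tot}-X|\le Ce^{-cV^2}.$$

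Next, cover $[0,V/\sqrt n]$ by $O(V\sqrt n)$ intervals of length at most $1/h$, where $h=\lfloor n/2\rfloor$. Apply (13) and Lemma 4(i) on $\mathcal G$, and use $X\le n^{3/2}$ off $\mathcal G$. Since $\Theta$, $W_I$ and $W_I'$ are independent, we obtain
$$\mathbb EX^2\le C(V).$$
By (16), also $\mathbb EX_V^2\le C$.

Finite variance implies $n\,\mathbb P(m_1>\sqrt n)\to0$, so $\mathbb P(\mathcal E^c)\to0$. For fixed $K$ and $N$, Proposition 8 in regime (A) and Cauchy–Schwarz give
$$\limsup_{n\to\infty}\mathbb E|X-X_V|\le C(V)\Big(\frac{K^2}N+\mathbb P(\Theta>K)^{1/2}\Big).$$
Let $N\to\infty$ and then $K\to\infty$. This shows that $\mathbb E|X-X_V|\to0$.

Together with (16), we have proved
$$\limsup_{n\to\infty}\mathbb E|X^{\rm tot}-X_\infty|\le Ce^{-cV^2}.$$
Letting $V\to\infty$ finishes the proof. ∎

**Proof of Theorem 2.** Use Proposition 8 in regime (B), with $r=3000$ and $N=\lceil n^{1/250}\rceil$. Then
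$$N^{-1}+N^9\delta_n=O(n^{-1/250}).$$
Put $V^2=4\epsilon_0\log n$, where $\epsilon_0\in(0,1/4]$ is so small that $M=O(n^{1/1000})$.

On the event $\Theta^2\le n^{1/1000}$ we obtain
$$\|\mathbf 1_{\mathcal E}(X-X_V)\|_r=O(n^{-1/500}).$$
Since all moments are finite, $\mathbb P(\mathcal E^c)$ and $\mathbb P(\Theta>n^\delta)$ are $O(n^{-3})$ for every fixed $\delta>0$. By Markov's inequality and (16), with probability $1-O(n^{-3})$,
$$|X-X_V|\le n^{-1/1000},\qquad|X_V-X_\infty|\le n^{-c\epsilon_0}.$$

It remains to bound (24). There are $O(\log n)$ terms with $nR_j^2\le\log^2n$, and Proposition 9(ii) applies to each of them. By Proposition 9(i), Lemma 3 and the bound on $\mathbb P(\mathcal G^c)$, the remaining terms have total expectation $O(e^{-c\log^2n})$. Markov's inequality then shows that
$$X^{\rm tot}-X\le n^{-\epsilon_1/2}$$
with probability $1-O(n^{-2})$.

Combining the three bounds proves the probability estimate for some $\epsilon>0$. The almost sure statement follows from the Borel–Cantelli lemma. ∎
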